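\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\mr}{\mathbf{R}}
\newcommand{\ms}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Two-Sparse Linear Programs in Nearly-Linear Bit Complexity\\ and Exact Generalized Minimum Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
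\maketitle

\begin{abstract}
We study linear programs with $m$ box-constrained variables and $n$ equations in which each variable appears in at most two equations. This class contains generalized maximum flow and generalized minimum cost flow. For rational data with numerators and denominators at most $W$, we compute a $\delta$-accurate solution with $\wt O(m\log(W/\delta))$ \emph{bit} operations in expectation. Jiang, Kapralov, Li and Sidford obtained $\wt O((m+n^{1.5})\,\polylog(W/\delta))$ arithmetic operations. Since our bound is nearly linear in the precision, it also gives an \emph{exact} optimal solution for integer data in $\wt O(mn\log W)$ bit operations. When $m=O(n)$ this matches the worst-case length of the answer up to logarithmic factors. The algorithm follows a central path on which the constraint matrix can be rounded without losing sparsity, and it does so by a recursion on the precision whose leaves are ordinary minimum cost flow problems with small integer data.
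\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{generalized flow} lives on a directed graph $G=(V,E)$ with $n$ vertices, $m$ edges, capacities $u_e\ge0$ and gains $\gamma_e>0$. When $f_e\in[0,u_e]$ units enter the edge $e$, the amount that arrives is $\gamma_ef_e$. The net inflow at a vertex $i$ is therefore
\[
\mathrm{im}_G(f)_i=\sum_{e\text{ enters }i}\gamma_ef_e-\sum_{e\text{ leaves }i}f_e .
\]
There are two basic optimization problems.
\begin{itemize}
\item \emph{Generalized maximum flow}: maximize $\mathrm{im}_G(f)_t$ while keeping the net inflow zero outside a given pair $\{s,t\}$.
\item \emph{Generalized minimum cost flow}: minimize $c^\top f$ subject to $\mathrm{im}_G(f)=d$.
\end{itemize}
Both are \emph{two-sparse LPs}, that is, programs
\begin{equation}\label{eq:LP}
\OPT=\min\{c^\top x:\ \ma^\top x=b,\ \ell\le x\le u\}
\end{equation}
in which each row of $\ma\in\R^{m\times n}$ has at most two nonzero entries. We discard empty equations, so $n\le 2m$.

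Jiang, Kapralov, Li and Sidford \cite{jkls25} solve \eqref{eq:LP} to accuracy $\delta$ in time $\wt O((m+n^{1.5})\log^{10}(W/\delta))$, where $W$ bounds the data. They ask whether the dependence on the size of the graph can be made almost linear. They also ask whether the exponent of the logarithm can be lowered, and whether $W$ can be replaced by a scale-invariant quantity.

The exponent matters a great deal for this problem. Gains multiply along paths, so a coordinate of an optimal solution can have $\Theta(n\log W)$ bits, and rounding to an exact solution calls for $\log(1/\delta)=\Theta(n\log W)$. Each additional power of $\log(1/\delta)$ then costs a factor of $n$. So does the length of the numbers, which a count of arithmetic operations ignores. We show that the exponent can be taken to be one, even when every bit operation is counted.

\subsection{Our Results}

Throughout, $\wt O(T)$ means $T\cdot\polylog(T)$. In particular it hides powers of $\log m$ and $\log\log(W/\delta)$, but no powers of $\log(W/\delta)$. We assume $W\ge2$.

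\begin{theorem}[Two-sparse LP]\label{thm:main}
Suppose that \eqref{eq:LP} is feasible and that its data are rationals whose numerators and denominators are at most $W$ in absolute value. Given $\delta\in(0,1)$, a Las Vegas algorithm finds $x$ with
\[
\|\ma^\top x-b\|_\infty\le\delta,\qquad \ell\le x\le u,\qquad c^\top x\le\OPT+\delta
\]
using $\wt O(m\log(W/\delta))$ bit operations in expectation. A deterministic algorithm does the same with an additional factor $m^{o(1)}$.
\end{theorem}

Up to logarithmic factors, this is the length of the input plus the length of $m$ numbers written to accuracy $\delta$. The parameter $W$ enters only through a preliminary rescaling. If we ask instead for error $\epsilon\max_e|\ma_{ei}|(u_e-\ell_e)$ in equation $i$ and error $\epsilon\max_e|c_e|(u_e-\ell_e)$ in the objective, then the guarantee is invariant under scaling of variables and equations. After the rescaling, the cost is $\wt O(m\log(1/\epsilon))$ with no condition measure at all (Theorem~\ref{thm:normalized}). That statement also covers real data, of which only the leading bits are read.

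\begin{theorem}[Exact two-sparse LP]\label{thm:exact}
Suppose that the data of \eqref{eq:LP} are integers of absolute value at most $W$, and that $\Delta\ge1$ is a known bound on the absolute values of the subdeterminants of $\ma$. A randomized algorithm w.h.p.\footnote{That is, with probability at least $1-m^{-a}$ for any constant $a$ fixed in advance.} returns an optimal vertex or correctly reports infeasibility, using $\wt O(m\log(W\Delta))$ bit operations in expectation. One may always take $\Delta=(2W)^n$, which gives $\wt O(mn\log W)$.
\end{theorem}

\begin{theorem}[Exact generalized flow]\label{thm:flow}
Let the capacities, costs and demands be integers, and let the gains be ratios of integers, all of absolute value at most $W$. Let $D$ be the least common denominator of the gains. Generalized minimum cost flow and generalized maximum flow can be solved exactly, w.h.p., with $\wt O(m(n\log W+\log D))$ bit operations in expectation. This is $\wt O(mn\log W)$ for fixed-point gains and at most $\wt O(m^2\log W)$ in general.
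\end{theorem}

On sparse graphs the exact bounds are optimal up to logarithmic factors among algorithms that write the solution as a list of fractions. Indeed, on a path with unit capacities and gains $1-1/W$, the unique maximum flow has the values $(1-1/W)^i$, and these take $\Omega(n^2\log W)$ bits in total. We do not know whether the exact bounds are optimal on dense graphs.

\subsection{Related Work}

\paragraph{Generalized flow.}
Table~\ref{tab:results} lists weakly polynomial bounds, and \cite{jkls25} gives a fuller history. Jiang, Li, Sidford and Zhang \cite{jlsz26} recently extended the approach of \cite{jkls25} to two-sparse convex objectives, with size dependence $m+n\sqrt m$. Even with a single logarithm and unit-cost arithmetic, these two bounds would give $n^{2.5}\log W$ for exact solutions on sparse graphs, where we use $\wt O(n^2\log W)$ bit operations. Strongly polynomial algorithms, with larger polynomial running times, are known for maximum flow (see \cite{ov20}) and for minimum cost flow \cite{dknov24} with gains.

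\begin{table}[ht]
\centering
\begin{tabular}{|c|l|c|l|}
\hline
\bf Year & \bf Authors & \bf Error & \bf Time\\ \hline
1989 & Vaidya \cite{v89} & exact & $m^{1.5}n^2\log W$\\
2008 & Daitch, Spielman \cite{ds08} & $\delta$ & $m^{1.5}\log^2(W/\delta)$\\
2014 & Lee, Sidford \cite{ls14} & $\delta$ & $m\sqrt n\log^2(W/\delta)$\\
2025 & Jiang, Kapralov, Li, Sidford \cite{jkls25} & $\delta$ & $(m+n^{1.5})\log^{10}(W/\delta)$\\ \hline
2026 & Theorem~\ref{thm:main} & $\delta$ & $m\log(W/\delta)$\\
2026 & Theorem~\ref{thm:flow} & exact & $m(n\log W+\log D)$\\ \hline
\end{tabular}
\caption{Generalized minimum cost flow, with $\wt O(\cdot)$ omitted. The last two rows count bit operations. The others count arithmetic operations.}
\label{tab:results}
\end{table}

\paragraph{Minimum cost flow.}
Ordinary minimum cost flow can be solved in almost-linear time \cite{cklpps22}, also deterministically \cite{bck23}, and in nearly-linear expected time by a recent preprint of Wice \cite{w26}. Theorem~\ref{thm:main} comes from a deterministic black-box reduction to this problem. Our nearly-linear bounds use \cite{w26}. With \cite{bck23} in its place, all our results hold with an extra factor $m^{o(1)}$.

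\paragraph{Bit complexity and borrowed ideas.}
The bit complexity of interior point methods for general LPs is studied in \cite{gpv23}, and Gleixner and Steffy \cite{gs20} solve LPs exactly by refining the output of a low-precision solver. Our recursion is modeled on the half-GCD algorithm of Knuth and Sch\"onhage \cite{s71}. Rescaling the vertices so that a gain matrix resembles an incidence matrix is central to \cite{ds08,jkls25}. Our central path estimates, and the separation of weights into layers, are in the style of Vavasis and Ye \cite{vy96}. Doubling the path parameter in each step is also the outer loop of \cite{w26}. We further use iterative refinement of convex objectives \cite{akps19}, the lattice arguments of Topkis \cite{t78}, the sign-doubling reduction of \cite{hmnt93}, and isolation by random costs \cite{ks01,ds08}.

\subsection{Organization}

Section~\ref{sec:overview} outlines the algorithm and Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:ordinary} and~\ref{sec:base} give low-precision solvers, first without gains and then with gains. Section~\ref{sec:path} contains the recursion on the precision. Section~\ref{sec:LP} proves the main theorems.

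\section{Technical Overview}\label{sec:overview}

After standard reductions, the dual of \eqref{eq:LP} asks us to minimize $h^\top y$ subject to $\ma y\le\one$, where each row of $\ma$ has at most one positive and one negative entry. We follow a central path and double its parameter $L=O(\log(mW/\delta))$ times. A doubling may cost only $\wt O(m)$ bit operations on average, which is too little to read the current point.

\subsection{Following the Path with Short Numbers}

To perform $k$ doublings we perform $k/2$ of them recursively, change coordinates around the point reached, round the resulting instance to about $k$ bits per edge, and recurse again. The cost then obeys $T(k)=2T(k/2)+\wt O(mk)$.

The difficulty is the rounding. Once the rows are divided by their slacks, the entries of $\ma$ can be as large as $2^L$, and it may matter that the gain of some cycle differs from one by $2^{-L}$. Orthogonalizing the columns would cure this, but it would destroy sparsity. We instead write
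\[
(\ma y)_e=w_e(y_i-y_j)+\rho_ey_j
\]
and look for a \emph{diagonal} scaling of the columns after which $|\rho_e|\le1$ and $\|y\|_\infty\le \mathrm{poly}(m)\|\ma y\|_\infty$. Both terms on the right are then at most $\mathrm{poly}(m)\|\ma y\|_\infty$. So it suffices to keep the leading bits of $w_e$ and of $\rho_e$ separately, however large $w_e$ is.

We arrange for the path to supply this scaling. We follow two feasible points $y+r$ and $y-r$ and add the barrier $-\sum_i\ln r_i$. The barrier pushes the two points apart in every coordinate, while their feasibility keeps $\ma r$ smaller than the slacks. These are the two required properties of the scaling $r$ (Lemma~\ref{lem:centered}).

\subsection{One Doubling by Ordinary Flows}

A single doubling minimizes a function $h^\top y+\sum_ef_e((\ma y)_e)$ to inverse-polynomial accuracy. This function is submodular, so it is enough to find good nonnegative steps. We search for such a step $d$ from above, repeatedly minimizing over the box $[d/2,d]$. Submodularity guarantees that a good step always remains below $d$.

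Inside a box we make multiplicative updates $y\mapsto y(1+q)$. The change in $(\ma y)_e$ is a multiple of $q_i-q_j$ plus a multiple of $q_j$. We modify the objective slightly so that it has enough curvature in $q_j$ to absorb the second term. What is left depends only on differences of $q$, so it is dual to an ordinary flow problem. The weights of that problem still span an exponential range. Only weights of similar size interact, which lets us cut it into pieces with polynomially bounded data.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Vectors.}
Products, quotients and inequalities of vectors are entrywise, as are the maximum $\vee$ and the minimum $\wedge$. We write $\tau_+=\max\{\tau,0\}$, $\one$ for the all-ones vector, and $\one_i$ for a unit vector. The diagonal matrices of vectors $r$ and $s$ are $\mr$ and $\ms$.

\paragraph{Model of computation.}
We count bit operations on a random access machine. Arithmetic on $k$-bit integers, including gcds and continued fraction reconstruction, costs $\wt O(k)$ \cite{s71,bz10}. A floating-point number is stored as a mantissa and a binary exponent. A procedure reads only those leading bits of its inputs that it needs.

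We fix a power of two $N$ that exceeds $m$ by a sufficiently large constant factor. All precisions and exponents will be $N^{O(1)}$, and factors $\polylog(N)$ are absorbed in $\wt O(\cdot)$. A quantity is \emph{bounded} if its absolute value is at most a known $N^{O(1)}$. A bounded number is \emph{computable} if, for each constant $a$, it can be found to error $N^{-a}$ in $\wt O(1)$ amortized time. A function is computable if its values at computable points are.

\paragraph{Gain matrices.}
Let $(V,E)$ be a directed multigraph of size $O(m)$, with loops allowed. A \emph{gain matrix} $\ma\in\R^{E\times V}$ is given by vectors $w$ and $\rho$ with $w\ge\rho_+$ through
\[
(\ma y)_e=w_e(y_i-y_j)+\rho_ey_j=w_ey_i-(w_e-\rho_e)y_j\qquad\text{for } e=(i,j).
\]
Thus $\rho=\ma\one$. Since both coefficients in the last expression are nonnegative, $\big|\ma|y|\big|\le|\ma y|$.

\paragraph{Norms.}
The \emph{weight} $\omega_e$ is the largest power of two that is at most $\max\{1,w_e\}$. Add a vertex $o$, at which every vector is zero, and an edge $(i,o)$ of weight one for each $i\in V$. Call the enlarged edge set $\ov E$. Define
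\[
\nabla_ey=\omega_e(y_i-y_j)\ \text{ for }e=(i,j)\in\ov E,\qquad \|y\|_\omega=\|\nabla y\|_\infty,\qquad \|h\|_\omega^*=\max_{\|y\|_\omega\le1}h^\top y .
\]
The coordinates of $y$ are among those of $\nabla y$, and $\|\ma y\|_\infty\le(2+\|\rho\|_\infty)\|y\|_\omega$. We will often use the product rules
\begin{equation}\label{eq:product}
\nabla_e(rq)=r_i\nabla_eq+q_j\nabla_er,\qquad (\ma(rq))_e=w_er_i(q_i-q_j)+(\ma r)_e\,q_j .
\end{equation}
Fix a maximum-weight spanning tree $\cT$ of $(V\cup\{o\},\ov E)$. A vector $y$ is \emph{explicit} if it is specified by fixed-point values of $\nabla_ey$ for $e\in\cT$. We never write out its coordinates in full.

\paragraph{Submodularity.}
A function $F$ is submodular if $F(y\vee y')+F(y\wedge y')\le F(y)+F(y')$. Functions of one coordinate are submodular, and so are sums of submodular functions.

\begin{fact}\label{fact:submodular}
If $f$ is convex and $p,p'$ are nondecreasing, then $y\mapsto f(p(y_i)-p'(y_j))$ is submodular.
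\end{fact}
\begin{proof}
The arguments of $f$ at $y\vee y'$ and $y\wedge y'$ lie between its arguments at $y$ and $y'$, and the two pairs have the same sum.
\end{proof}

\paragraph{Flow calls.}
A \emph{flow call} returns optimal vertex potentials for an ordinary minimum cost flow problem with $O(m\log N)$ arcs and bounded integer data.

\begin{theorem}[{\cite[Theorem 2.1]{w26}, \cite[Theorem 1.1]{bck23}}]\label{thm:mcf}
A flow call can be answered by a Las Vegas algorithm in $\wt O(m)$ expected time, and by a deterministic algorithm in $m^{1+o(1)}\polylog(N)$ time.\footnote{The second result is stated for flows. One more call gives potentials. In the residual graph of an optimal flow, add a source with free arcs to all vertices, make the capacities ample, and ship one unit to every vertex. The support of an optimal shipment reaches every vertex and consists of shortest-path arcs, so a graph search recovers the distances.}
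\end{theorem}

\section{Ordinary Graphs with Widely Varying Weights}\label{sec:ordinary}

This section treats objectives that depend only on $\nabla q$. The point of the following theorem is that its cost does not grow with the range of the weights, apart from the length of their exponents.

\begin{theorem}[Separable objectives]\label{thm:ordinary}
Let $K\ge1$ be bounded. For $e\in\ov E$ let $J_e\subseteq[-K,K]$ be an interval with computable endpoints that contains $0$, and let $\varphi_e:\R\to\R$ be computable, convex and $K$-Lipschitz with $\varphi_e(0)=0$. Put $\cM(q)=\sum_e\varphi_e(\nabla_eq)$. With one flow call and $\wt O(m)$ bit operations we can find an explicit $q$ such that each $\nabla_eq$ is within $1/K$ of $J_e$, and
\[
\cM(q)\le\tfrac16\cM(q^*)+1/K\qquad\text{whenever }\nabla_eq^*\in J_e\text{ for all }e .
\]
\end{theorem}

We first prove two lemmas, both of which are used again later.

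\begin{lemma}[Rounding vectors and functionals]\label{lem:round}
Let $k\ge\log N$. Each of the following takes $\wt O(mk)$ bit operations.
\begin{enumerate}
\item Given an explicit $y$ with $\|y\|_\omega\le2^k$, compute $\nabla y$ to error $2^{-k}$.
\item Given $\nabla y$ to error $2^{-k}$, where $\|y\|_\omega\le2^k$, compute an explicit $\wt y$ with $\|\wt y-y\|_\omega\le N2^{-k}$.
\item Given $\phi\in\R^{\ov E}$ with $\|\phi\|_\infty\le2^k$, compute $\wt\phi$ with $O(k)$-bit entries such that $\|\nabla^\top(\wt\phi-\phi)\|^*_\omega\le2^{-k}$ and $\|\wt\phi\|_\infty\le\|\nabla^\top\phi\|_\omega^*+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\nabla y=\mm(\nabla y)_\cT$, where $\mm_{ef}=\pm\omega_e/\omega_f$ if $f$ lies on the tree path between the ends of $e$, and $\mm_{ef}=0$ otherwise. Since $\cT$ has maximum weight, $|\mm_{ef}|\le1$. Part 2 follows by keeping the given values on $\cT$. For Part 3, the vector $\mm^\top\phi$, extended by zero outside $\cT$, defines the same functional as $\phi$. Each column of $\mm$ equals $\nabla y$ for some $y$ with $\|y\|_\omega\le1$, so $\|\mm^\top\phi\|_\infty\le\|\nabla^\top\phi\|^*_\omega$. It remains to multiply by $\mm$ and by $\mm^\top$.

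Root $\cT$, and consider the $O(m\log m)$ upward paths whose length is a power of two. Each of them with more than one edge is the union of two shorter ones, and every tree path is an edge-disjoint union of $O(\log m)$ of them. This gives a circuit for $\mm$ with $O(m\log m)$ additions and subtractions, together with scalings by powers of two. Input $f$ reaches output $e$ along exactly one route if $\mm_{ef}\ne0$, and along none otherwise. The reversed circuit computes $\mm^\top$ and has the same property. If we evaluate either circuit in floating point with relative precision $\epsilon$, the error in an output is at most $N^{O(1)}\epsilon$ times the sum of the absolute values of its terms. Each term is at most $2^k$, so mantissas of $O(k)$ bits suffice.
\end{proof}

By Parts 1 and 2 and \eqref{eq:product}, we can form sums and products of explicit vectors, and evaluate $\ma y$, to $k$ bits in $\wt O(mk)$ time, provided that the norms involved and $\|\rho\|_\infty$ are $2^{O(k)}$.

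\begin{lemma}[Dyadic interpolation]\label{lem:hinge}
Let $\varphi$ be convex and $K$-Lipschitz with $\varphi(0)=0$, and let $\varepsilon\le1\le R$ be powers of two. There is a function
\[
\wh\varphi(\tau)=g\tau+\sum_{c\in\{\pm\varepsilon,\pm2\varepsilon,\pm4\varepsilon,\dots,\pm R\}}u_c\,(\tau/c-1)_+,\qquad u_c\ge0,
\]
such that $\wh\varphi\ge\varphi-K\varepsilon$ everywhere and $\wh\varphi(\tau/2)\le\varphi(\tau)/2+2K\varepsilon$ for $|\tau|\le R$. Its coefficients are computable if $\varphi$ is computable and $K,R,1/\varepsilon$ are bounded.
\end{lemma}
\begin{proof}
Let $\ov\varphi$ interpolate $\varphi$ linearly between consecutive nodes $c$, with slopes $\pm K$ outside $[-R,R]$. It is convex and $K$-Lipschitz, $\ov\varphi\ge\varphi$, and $0\le\ov\varphi(0)\le K\varepsilon$. Put $\wh\varphi=\ov\varphi-\ov\varphi(0)$. If $\varepsilon\le|\tau|/2$, then $\tau/2$ lies between two consecutive nodes that are themselves between $0$ and $\tau$. At both nodes $\varphi(c)\le(c/\tau)\varphi(\tau)$, so $\ov\varphi(\tau/2)\le\varphi(\tau)/2$. If $|\tau|/2<\varepsilon$, then $\wh\varphi(\tau/2)$ and $\varphi(\tau)/2$ are both at most $K\varepsilon$ in absolute value.
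\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordinary}]
Let $B$ be a large constant power of $N$. Call an error \emph{negligible} if it is $(NK)^{O(1)}/B$, with an exponent that does not depend on $B$. In this proof we regard vectors as functions on $V\cup\{o\}$ modulo constants.

\textbf{Subproblems.} The \emph{level} of an edge is $\lfloor\log_B\omega_e\rfloor$. Let $E_l$ consist of the edges of levels $l-1$ and $l$. For each nonempty $E_l$, contract all edges of level greater than $l$ and minimize
\begin{equation}\label{eq:window}
\sum_{e\in E_l}\wh\varphi_e(\nabla_eq^l)\qquad\text{subject to}\qquad \nabla_eq^l\in J_e\ \ (e\in E_l),\qquad 0\le q^l\le NK/B^l .
\end{equation}
Here $\wh\varphi_e$ comes from Lemma~\ref{lem:hinge} with $\varepsilon=1/B$ and $R\in[K,2K]$. Contracted vertices that do not meet $E_l$ are omitted and get the value zero. Every edge lies in two subproblems, so their total size is $O(m)$. They can be built by union--find in decreasing order of level.

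In the variables $x=B^lq^l$ all data of \eqref{eq:window} are bounded, because $\omega_e/B^l\in[1/B,B]$ on $E_l$. Write the bounds on $x$ as differences with one new vertex. The problem then has linear terms in the differences, terms $\upsilon(x_i-x_j-\gamma)_+$, and constraints $x_i-x_j\le\gamma$, with $\upsilon,\gamma\ge0$. Round these data upward to multiples of $B^{-3}$, with error $O(B^{-3})$. This changes the objective negligibly and relaxes the constraints negligibly.

The rounded problem is the dual of a minimum cost flow problem. The linear terms give the demands, each term $\upsilon(x_i-x_j-\gamma)_+$ gives an arc of cost $\gamma$ and capacity $\upsilon$, and each constraint gives an uncapacitated arc of cost $\gamma$. Our problem is feasible and its objective is bounded, so there is a basic optimal flow. Its entries are at most the sum of the finite capacities and absolute demands. We may therefore give the uncapacitated arcs any larger capacity without changing the optimal potentials. One flow call on the disjoint union solves all the subproblems.

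\textbf{The output.} Put $q=\frac13\sum_lq^l$, and let $e$ have level $l$. Subproblems with index below $l$ contribute nothing to $\nabla_eq$. Those with index at least $l+2$ contribute $O(NK/B)$ in total, by the bounds on their values. Up to negligible error, therefore, $\nabla_eq=\frac13(\nabla_eq^l+\nabla_eq^{l+1})$. This lets us make $q$ explicit by Lemma~\ref{lem:round}(2). Since $0\in J_e$ and $\varphi_e(0)=0$, convexity gives, up to negligible errors,
\begin{equation}\label{eq:combine}
\nabla_eq\in J_e,\qquad \cM(q)\le\frac13\sum_l\sum_{e\in E_l}\varphi_e(\nabla_eq^l).
\end{equation}

\textbf{Comparison with $q^*$.} Write $q^*$ as a positive combination of the indicators of its at most $N$ proper superlevel sets. Assign to each set the largest level of an edge that crosses it, and let $q^{*l}$ be the part of the combination assigned to $l$. For a fixed $e$, all terms contribute to $\nabla_eq^*$ with the same sign. Hence a set of level $l$ has coefficient at most $K/B^l$, and $\nabla_eq^{*l}\in J_e$. Also $q^{*l}$ is constant across edges of level greater than $l$. Thus $q^{*l}/2$ is feasible for \eqref{eq:window}, and Lemma~\ref{lem:hinge} gives
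\[
\sum_{e\in E_l}\varphi_e(\nabla_eq^l)\le\frac12\sum_{e\in E_l}\varphi_e(\nabla_eq^{*l})
\]
up to negligible error. A convex function that vanishes at $0$ is superadditive on arguments of equal sign. So for $e$ of level $l$,
\[
\varphi_e(\nabla_eq^{*l})+\varphi_e(\nabla_eq^{*(l+1)})\le\varphi_e\big(\nabla_eq^{*l}+\nabla_eq^{*(l+1)}\big).
\]
The argument on the right differs negligibly from $\nabla_eq^*$, as it did for $q$. Sum over $e$, use \eqref{eq:combine}, and choose $B$ so that the errors total at most $1/K$.
\end{proof}

\section{Low-Precision Minimization with Gains}\label{sec:base}

This section gives the solver used at the leaves of the recursion. Its hypotheses involve only the norm $\|\cdot\|_\omega$, so the entries of $\ma$ may be exponentially large.

\begin{theorem}[Low-precision solver]\label{thm:base}
Let $K\ge1$ be a bounded integer. Let $\ma$ be a gain matrix with $\|\rho\|_\infty\le K$, let $h=\nabla^\top\phi$ with $\|\phi\|_\infty\le K$, and let the functions $f_e$ be convex and $K$-Lipschitz. Assume that $w_e/\omega_e$, $\rho_e$, $\phi_e$ and $f_e$ are computable. Suppose that
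\[
F(y)=h^\top y+\sum_{e\in E}f_e((\ma y)_e)
\]
satisfies $\|y\|_\omega\le K$ whenever $F(y)\le F(0)+1$. Then with $O(\log^5N)$ flow calls and $\wt O(m)$ bit operations we can find an explicit $y$ with $F(y)\le\min F+1/K$.
\end{theorem}

The function $F$ is submodular by Fact~\ref{fact:submodular}, and its Lipschitz constant in $\|\cdot\|_\omega$ is bounded. By convexity,
\begin{equation}\label{eq:coercive}
\|y\|_\omega\le K\max\{1,F(y)-F(0)\}\qquad\text{for all }y .
\end{equation}
The theorem will follow by iterating the next lemma.

\begin{lemma}[Nonnegative step]\label{lem:step}
Let $y^0$ be explicit with $F(y^0)\le F(0)+1$, let $\eta\in(0,1)$ have bounded inverse, and put $G(d)=F(y^0+d)-F(y^0)$. With $O(\log^4N)$ flow calls and $\wt O(m)$ bit operations we can find an explicit $d$ of bounded norm such that $G(d)\le\frac14G(d^*)+\eta$ for every $d^*\ge0$ with $\|d^*\|_\omega\le2K$.
\end{lemma}

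\subsection{A Surrogate Objective}

Apply Lemma~\ref{lem:hinge} to each function $\tau\mapsto f_e((\ma y^0)_e+\tau)-f_e((\ma y^0)_e)$, with a bounded $R\ge(K+2)(2K+1)$. This turns $G$ into
\[
H(d)=g^\top d+\sum_au_a\,(z_a(d)-1)_+ .
\]
The index $a=(e,c)$ takes $O(m\log N)$ values, $z_a(d)=(\ma d)_e/c$, and $g^\top d$ is a combination of the $\nabla_ed$ with computable coefficients. For each $a$ we name the ends of $e$ so that
\[
z_a(d)=\beta_ad_i-\beta'_ad_j,\qquad\beta_a,\beta_a'\ge0 ;
\]
this swaps them when $c<0$. In a term with index $a$, the letters $i$ and $j$ always refer to these ends. Both $\beta_a/\omega_e$ and $U=\sum_au_a$ are bounded. We choose $\varepsilon=N^{-O(1)}$ so small that
\begin{equation}\label{eq:GH}
G(d)\le H(d)+\frac\eta8,\qquad G(d+\varepsilon\one)\le G(d)+\frac\eta8,\qquad H(d/2)\le\frac{G(d)}2+\frac\eta8 ,
\end{equation}
the first two for all $d$ and the third for $\|d\|_\omega\le2K+1$.

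For integers $T\ge1$ and $P\ge4$ define
\[
\alpha=\frac1{4T},\qquad \theta=\frac{\alpha}{400P},\qquad \psi(\tau)=\alpha\ln\frac K\tau,\qquad S(t)=\frac1P\ln(1+e^{Pt}).
\]
Our surrogate is the following function on the positive orthant:
\[
\Phi(d)=g^\top d+\sum_au_a\,S\big(z_a(d)-1+\psi(d_j)\big).
\]
It is convex, because $S$ is convex and increasing and $\psi$ is convex. It is submodular by Fact~\ref{fact:submodular}, because $\psi$ is decreasing. On $\Omega=[2^{-T}K,K]^V$ we have $0\le\psi\le\frac14$. Since $t_+\le S(t)\le(t+\frac14)_++e^{-P/4}$, it follows that
\begin{equation}\label{eq:HPhi}
H(d)\le\Phi(d)\le\tfrac12H(2d)+Ue^{-P/4}\qquad\text{for }d\in\Omega .
\end{equation}

As $\psi(K)=0$ and $\ma\one=\rho$, the number $\Phi(K\one)-\inf H$ is bounded independently of $T$ and $P$. We can thus choose, in this order, $T=O(\log N)$, $\zeta$, and $P=O(\log N)$ with
\[
2^{-T}K\le\frac\varepsilon4,\qquad 2^{-T}\big(\Phi(K\one)-\inf H\big)\le\frac\eta8,\qquad \zeta=\frac\eta{8(T+2)},\qquad Ue^{-P/4}\le\frac{\theta\zeta}{100}.
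\]
By \eqref{eq:coercive}, \eqref{eq:GH} and \eqref{eq:HPhi}, there is one bound $N^{O(1)}$ on the norm of every $d\in\Omega$ with $\Phi(d)\le\Phi(K\one)+2$. All iterates below are of this kind, so the bounds do not deteriorate from one iteration to the next.

\subsection{Minimizing over a Box}

\begin{lemma}[Box minimization]\label{lem:box}
Let $d$ be explicit with $[d/2,d]\subseteq\Omega$ and $\Phi(d)\le\Phi(K\one)+1$. With $O(\log^3N)$ flow calls and $\wt O(m)$ bit operations we can find an explicit point of $[d/2,d]$ that minimizes $\Phi$ over this box up to additive error $\zeta$.
\end{lemma}

We need an estimate on the nonnegative convex function $D_t(\tau)=S(t+\tau)-S(t)-S'(t)\tau$.

\begin{fact}\label{fact:softplus}
If $0\le\lambda\le1/(6P)$ and $|\tau|\le\lambda(|t|+2)$, then $D_t(\tau)\le9P\lambda^2S'(t)+e^{-P/2}$.
\end{fact}
\begin{proof}
We have $S''\le PS'$ and $S''(x)\le Pe^{-P|x|}$. If $|t|\le1$, then $|\tau|\le3\lambda\le1/(2P)$. Hence $S'\le2S'(t)$ between $t$ and $t+\tau$, and $D_t(\tau)\le PS'(t)\tau^2$. If $|t|>1$, then $|\tau|\le|t|/(2P)$, so $D_t(\tau)\le\frac12Pe^{-P|t|/2}\tau^2\le t^2e^{-P|t|/2}\le e^{-P/2}$.
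\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
We maintain an explicit $y$ in the box with $\Phi(y)\le\Phi(d)+1$, starting from $y=d$. Let $y^*$ minimize $\Phi$ over the box, and put $\Gamma=\Phi(y)-\Phi(y^*)$ and $q^*=y^*/y-\one$. The entries of $q^*$ lie in $[-\frac12,1]$. Since $\|y\|_\omega$, $\|y^*\|_\omega$ and $\|1/y\|_\infty$ are bounded, $\|q^*\|_\omega\le K'$ for a bounded $K'$.

\textbf{The model.} Put $t_a=z_a(y)-1+\psi(y_j)$ and $D_a=D_{t_a}$. For $q\in[-\frac12,1]^V$, passing from $y$ to $y(\one+q)$ increases the argument of $S$ in term $a$ by $\delta_a+\chi_a$, where
\[
\delta_a=\beta_ay_i(q_i-q_j),\qquad \chi_a=z_a(y)q_j-\alpha\ln(1+q_j).
\]
As $|z_a(y)|\le|t_a|+1$, we have $|\chi_a|\le(|t_a|+2)|q_j|$. Define the linear function
\[
\Lambda(q)=g^\top(yq)+\sum_au_aS'(t_a)\big(\delta_a+(z_a(y)-\alpha)q_j\big).
\]
Then
\begin{equation}\label{eq:expand}
\Phi(y(\one+q))-\Phi(y)=\Lambda(q)+\sum_au_a\Big[D_a(\delta_a+\chi_a)+\alpha S'(t_a)\big(q_j-\ln(1+q_j)\big)\Big],
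\end{equation}
and $q_j^2/4\le q_j-\ln(1+q_j)\le q_j^2$. We compare \eqref{eq:expand} with the model
\[
\cM(q)=\Lambda(q)+\sum_au_a\Big[\tfrac12D_a(2\delta_a)+19P\,S'(t_a)\,q_j^2\Big].
\]

\textbf{The model is an upper bound.} Let $\|q\|_\infty\le1/(12P)$. By convexity, $D_a(\delta_a+\chi_a)\le\frac12D_a(2\delta_a)+\frac12D_a(2\chi_a)$. Fact~\ref{fact:softplus} with $\lambda=2|q_j|$ bounds the last term by $18PS'(t_a)q_j^2+e^{-P/2}$. Hence
\begin{equation}\label{eq:upper}
\Phi(y(\one+q))-\Phi(y)\le\cM(q)+Ue^{-P/2}.
\end{equation}

\textbf{The model has a good solution.} Evaluate $\delta_a$ and $\chi_a$ at $q^*$. Convexity, followed by Fact~\ref{fact:softplus} with $\lambda=4\theta|q^*_j|$, gives
\begin{align*}
\tfrac12D_a(2\theta\delta_a)&\le\theta D_a(\delta_a+\chi_a)+\tfrac12D_a\Big(-\frac{2\theta}{1-2\theta}\chi_a\Big)\\
&\le\theta D_a(\delta_a+\chi_a)+72P\theta^2S'(t_a)(q^*_j)^2+e^{-P/2}.
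\end{align*}
Our choice of $\theta$ ensures $(72+19)P\theta^2\le\theta\alpha/4$. Comparing with \eqref{eq:expand} at $q^*$, we obtain
\begin{equation}\label{eq:lower}
\cM(\theta q^*)\le-\theta\Gamma+Ue^{-P/2}.
\end{equation}

\textbf{One iteration.} Each $\delta_a$ is a computable multiple of some $\nabla_eq$, and $q_j=\nabla_{(j,o)}q$. By \eqref{eq:product}, $\Lambda(q)$ is a computable combination of the $\nabla_eq$. So $\cM$ has the form required by Theorem~\ref{thm:ordinary}, once the squares are continued linearly outside $[-1,1]$. Take
\[
J_e=[-K',K']\ \text{ for }e\in E,\qquad J_{(j,o)}=\{\tau\in[-\theta,\theta]:\ d_j/2\le y_j(1+\tau)\le d_j\}.
\]
The vector $\theta q^*$ satisfies these constraints. Let $\epsilon_1\le\theta$ have bounded inverse. Theorem~\ref{thm:ordinary} returns $q$ with $\|q\|_\omega\le K'+1$ and $\|q\|_\infty\le2\theta$, such that $y'=y(\one+q)$ lies within $K\epsilon_1$ of the box in each coordinate. By \eqref{eq:upper} and \eqref{eq:lower},
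\[
\Phi(y')-\Phi(y)\le-\theta\Gamma/6+2Ue^{-P/2}+\epsilon_1 .
\]
The next iterate is an explicit vector within $\epsilon_1$ of $(1-\epsilon_2)y'+\epsilon_2\cdot\frac34d$ in $\|\cdot\|_\omega$. It lies in the box if $(K+1)\epsilon_1\le\epsilon_2\min_jd_j/4$. The Lipschitz constant of $\Phi$ on the vectors that are at least $d/4$ is bounded, and the norms of $y'$ and $d$ are bounded independently of $\epsilon_1$. So we can choose first $\epsilon_2$ and then $\epsilon_1$, both inverse-polynomial, such that the new value of $\Gamma$ is at most
\[
(1-\theta/6)\Gamma+\theta\zeta/12 .
\]
This preserves $\Phi(y)\le\Phi(d)+1$, and $\Gamma\le\zeta$ holds after $O(\theta^{-1}\log N)=O(\log^3N)$ iterations.
\end{proof}

\subsection{Descending Through Boxes}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $d^0=K\one$, and for $l<T$ let $d^{l+1}$ be the output of Lemma~\ref{lem:box} on $d^l$. The lemma applies because $2^{-l}K\le d^l\le K$ and $\Phi(d^l)\le\Phi(d^0)+l\zeta$. We return $d^T$.

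For the analysis put $\xi^0=(d^*+\varepsilon\one)/4\in\Omega$ and $\xi^{l+1}=\xi^l\wedge d^{l+1}$, so that $\xi^l\le d^l$ for all $l$. The vector $\xi^l\vee d^{l+1}$ lies in $[d^l/2,d^l]$. Submodularity therefore gives
\[
\Phi(\xi^{l+1})\le\Phi(\xi^l)+\Phi(d^{l+1})-\Phi(\xi^l\vee d^{l+1})\le\Phi(\xi^l)+\zeta .
\]
The midpoint of $d^l$ and $\xi^l$ lies in the same box, so $\Phi(d^{l+1})\le\frac12\Phi(d^l)+\frac12\Phi(\xi^l)+\zeta$. Together these imply
\[
\Phi(d^T)-\Phi(\xi^0)\le2^{-T}\big(\Phi(d^0)-\Phi(\xi^0)\big)+(T+2)\zeta\le\eta/4 .
\]
Finally, \eqref{eq:GH} and \eqref{eq:HPhi} give $G(d^T)\le\Phi(d^T)+\eta/8$ and $\Phi(\xi^0)\le\frac14G(d^*)+\eta/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Let $y^*$ minimize $F$, and start from $y=0$. Apply Lemma~\ref{lem:step} to $F$ at $y$, and to $F(-\,\cdot)$ at $-y$. The vectors $(y^*-y)_+$ and $(y-y^*)_+$ have norm at most $2K$. We thus get points $y^+$ and $y^-$ with
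\[
F(y^+)+F(y^-)-2F(y)\le\tfrac14\big(F(y\vee y^*)+F(y\wedge y^*)-2F(y)\big)+2\eta\le\tfrac14\big(F(y^*)-F(y)\big)+2\eta .
\]
Replace $y$ by an explicit approximation of $(y^++y^-)/2$. The error $\Gamma=F(y)-F(y^*)$ becomes at most $\frac78\Gamma+2\eta$. With $\eta=1/(32K)$ the condition $F(y)\le F(0)+1$ persists, and $O(\log N)$ rounds give $\Gamma\le1/K$.
\end{proof}

\section{Following the Central Path in Nearly-Linear Bit Complexity}\label{sec:path}

This section develops the recursion on the precision. We begin with the path that it follows.

\begin{definition}[Instances and centrality]\label{def:instance}
An \emph{instance} is a pair $I=(\ma,h)$ of a gain matrix and a vector $h\in\R^V$. The \emph{slacks} of a point $z=(y,r)\in\R^V\times\R^V$ are the $\nu=2|E|+|V|\le N$ entries of
\[
\sigma(z)=\big(\one-\ma(y+r),\ \ \one-\ma(y-r),\ \ r\big).
\]
For $t\ge1$ put
\[
\Psi_t(z)=t\,h^\top y-\sum_l\ln\sigma_l(z),\qquad \gap^I_t(z)=\Psi_t(z)-\inf\Psi_t,
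\]
where both are $+\infty$ unless all slacks are positive. The instance is \emph{centered} if $\gap_1^I(z^0)\le1$ for $z^0=(0,\one)$. It is \emph{explicit} if $w$ is given in floating point, $\rho$ is given in fixed point, and $h$ is given as $\nabla^\top\phi$ for a fixed-point $\phi$ with $\|\phi\|_\infty\le N^{C+1}$. Here $C$ is the absolute constant of Lemma~\ref{lem:centered}.
\end{definition}

\begin{theorem}[Path following]\label{thm:path}
Given an explicit centered instance $I$ and a power of two $k\le N^{O(1)}$, the procedure $\textsc{Follow}(I,k)$ below returns an explicit $z$ with $\gap^I_{2^k}(z)\le(1+2\log_2k)/N$. It uses $O(k\log^5N)$ flow calls and $\wt O(mk)$ bit operations.
\end{theorem}

\subsection{Centered Instances Can Be Rounded}

\begin{lemma}[Conditioning]\label{lem:centered}
There is an absolute constant $C$ such that every centered instance has the following properties.
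\begin{enumerate}
\item $\|\rho\|_\infty<1$, $\|h\|^*_\omega\le N^C$, and $\|v\|_\omega\le N^C\|\ma v\|_\infty$ for all $v$.
\item For $t\ge1$ the set $Z_t=\{z:\gap^I_t(z)\le2\}$ is compact. Each $(y,r)\in Z_t$ has all slacks in $[N^{-C}/t,N^C]$ and satisfies $\|y\|_\omega,\|r\|_\omega\le N^C$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Minimizers.} The slacks of $z^0$ are $\one-\rho$, $\one+\rho$ and $\one$, so $\|\rho\|_\infty<1$. If $\ma v=0$ for some $v\ne0$, then $\ma|v|=0$, and $\Psi_1$ tends to $-\infty$ as $r$ grows along $|v|$. Hence $\sigma$ is injective. Along a ray on which $\Psi_1$ does not increase, no slack decreases, some slack increases, and the linear term cannot increase. So $\Psi_1$ would again tend to $-\infty$. Thus no such ray exists, and $\Psi_1$ has compact sublevel sets.

At a minimizer $z_t=(y_t,r_t)$ of $\Psi_t$ the gradient vanishes, which says that
\begin{equation}\label{eq:identity}
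\sum_l\frac{\sigma_l(z)}{\sigma_l(z_t)}=\nu+t\,h^\top(y-y_t)\qquad\text{for all }z=(y,r).
\end{equation}
For $t=1$ this writes $h^\top y$ as a constant plus a positive combination of all the slacks. It follows that every $\Psi_t$ has compact sublevel sets and a minimizer. By \eqref{eq:identity},
\begin{equation}\label{eq:gap}
\gap^I_t(z)=\sum_l(\vartheta_l-1-\ln\vartheta_l),\qquad\text{where }\vartheta_l=\sigma_l(z)/\sigma_l(z_t).
\end{equation}
In particular, the slacks of a point of $Z_t$ are within a constant factor of those of $z_t$.

\textbf{Part 1.} Put $s^\pm=\one-\ma(y_1\pm r_1)$ and $s=(s^++s^-)/2$. Since $z^0\in Z_1$, the entries of $s$ and $r_1$ are $\Theta(1)$. Apply \eqref{eq:identity} with $t=1$ to the point $(y_1,0)$, whose slacks are $(s,s,0)$. This gives $s\le\nu s^\pm$, so all slacks of $z_1$ lie between $\Omega(1/\nu)$ and $O(1)$.

Now let $\|\ma v\|_\infty\le\min_es_e$. Since $\big|\ma|v|\big|\le|\ma v|$, the point $(y_1,|v|)$ has nonnegative slacks, and \eqref{eq:identity} gives $|v|\le\nu r_1$. By homogeneity, $\|v\|_\infty=O(\nu)\|\ma v\|_\infty$ for all $v$. As $w_e|v_i-v_j|\le|(\ma v)_e|+|v_j|$, also $\|v\|_\omega=O(\nu)\|\ma v\|_\infty$. The bound on $h$ follows from the optimality condition in $y$, which is
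\begin{equation}\label{eq:kkt}
h+\ma^\top(1/s^++1/s^-)=0 .
\end{equation}

\textbf{Part 2.} Apply \eqref{eq:identity} with parameter $1$ to $z_t$, and with parameter $t$ to $z_1$. Dividing the second equation by $t$ and adding gives
\[
\sum_l\Big(\frac{\sigma_l(z_t)}{\sigma_l(z_1)}+\frac{\sigma_l(z_1)}{t\,\sigma_l(z_t)}\Big)=\nu+\frac\nu t\le2\nu .
\]
This bounds the slacks on $Z_t$. Hence $\ma y$ and $\ma r$ are bounded there, and Part 1 bounds the norms.
\end{proof}

We say that $\wt I=(\wt\ma,\wt h)$ is \emph{$\epsilon$-close} to $I=(\ma,h)$ if $\|\wt h-h\|^*_\omega\le\epsilon$ and $\|(\wt\ma-\ma)v\|_\infty\le\epsilon\|v\|_\omega$ for all $v$. Here $\omega$ denotes the weights of $I$.

\begin{lemma}[Perturbation]\label{lem:perturb}
Let $I$ be centered, let $t\ge1$, and let $\wt I$ be $(N^{-2C-3}/t)$-close to $I$. If one of $\gap^I_t(z)$ and $\gap^{\wt I}_t(z)$ is at most $1$, then they differ by at most $1/N$.
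\end{lemma}
\begin{proof}
By Lemma~\ref{lem:centered}, on $Z_t$ the perturbation changes each slack by a relative amount of at most $2N^{-3}$, and it changes the linear term by at most $N^{-3}$. So $|\wt\Psi_t-\Psi_t|\le1/(2N)$ on $Z_t$. On the boundary of $Z_t$ we get $\wt\Psi_t\ge\wt\Psi_t(z_t)+2-1/N$, and by convexity this also holds outside $Z_t$. Therefore $Z_t$ contains the minimizers of both functions, and every point at which either gap is at most $1$. The claim follows.
\end{proof}

\subsection{Recentering}

Let $z=(y,r)$ have positive slacks, and put $s=\one-\ma y$. Define
\[
I[z,t]=(\ms^{-1}\ma\mr,\ t\,\mr h),\qquad z\circ(y',r')=(y+ry',\ rr').
\]
By \eqref{eq:product}, $\ms^{-1}\ma\mr$ is the gain matrix with data
\begin{equation}\label{eq:newdata}
w'_e=w_er_i/s_e,\qquad \rho'_e=(\ma r)_e/s_e\qquad\text{for }e=(i,j).
\end{equation}
The slacks of $z\circ z'$ in $I$ are those of $z'$ in $I[z,t]$, multiplied by $(s,s,r)$. Consequently
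\begin{equation}\label{eq:compose}
\gap^{I[z,t]}_{t'}(z')=\gap^I_{tt'}(z\circ z').
\end{equation}
Since $z\circ z^0=z$, the instance $I[z,t]$ is centered whenever $\gap_t^I(z)\le1$.

\begin{lemma}[Recentering]\label{lem:recenter}
Let $I$ be explicit and centered, let $t=2^k$, let $z$ be explicit with $\gap_t^I(z)\le1$, and let $k'\ge k+\log N$. In $\wt O(mk')$ bit operations we can find an explicit $\wt I$ that is $2^{-k'}$-close to $I[z,t]$. Its weights are within a factor $2$ of those of $I[z,t]$, and within a factor $N^{O(1)}t$ of those of $I$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:centered}, the entries of $r$ and $s$ lie in $[N^{-C}/t,N^C]$. We compute $\nabla r$, $s$ and $\ma r$ to $O(k')$ bits by Lemma~\ref{lem:round}. From \eqref{eq:newdata} we get $\wt w\ge w'$ with relative error at most $2^{-k'-2}$, and $\wt\rho\le\rho'$ with absolute error at most $2^{-k'-1}$. These define a gain matrix with the required closeness and weights.

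For the objective, \eqref{eq:product} gives
\[
(t\,\mr h)^\top v=t\sum_{e=(i,j)\in\ov E}\phi_e\big(r_i\nabla_ev+v_j\nabla_er\big),\qquad \nabla_ev=\frac{\omega_e}{\wt\omega_e}\wt\nabla_ev .
\]
So $t\,\mr h=\wt\nabla^\top\phi'$ for a vector $\phi'$ with entries $2^{O(k')}$, which we can compute to $O(k')$ bits. The instance $I[z,t]$ is centered, so this functional has dual norm at most $2N^C$ for the weights $\wt\omega$. Lemma~\ref{lem:round}(3) now replaces $\phi'$ by a vector with entries at most $N^{C+1}$, with the required error.
\end{proof}

\subsection{The Recursion}

\begin{lemma}[One doubling]\label{lem:leaf}
Let $I$ be explicit and centered, let $t\in\{1,2\}$, and let $a$ be a constant. With $O(\log^5N)$ flow calls and $\wt O(m)$ bit operations we can find an explicit $z$ with $\gap^I_t(z)\le N^{-a}$.
\end{lemma}
\begin{proof}
Use the variables $p^\pm=y\pm(r-\one)$, so that $z^0$ is the origin. The slacks are affine functions of the rows $\ma p^+$, $\ma p^-$ and $p^+-p^-$. These rows form a gain matrix on two copies of $V$, with row sums in $[-1,1]$. Its norm is within a constant factor of $\|y\|_\omega+\|r-\one\|_\omega$.

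Obtain $F$ from $\Psi_t$ by continuing $-\ln$ along its tangent below $N^{-C}/2$. Then $F\le\Psi_t$, the terms of $F$ have bounded Lipschitz constants, and $F=\Psi_t$ on $Z_t$ by Lemma~\ref{lem:centered}. By convexity $z_t$ minimizes $F$, and for $\lambda\ge1$,
\[
F(z)\le\min F+2\lambda\quad\Longrightarrow\quad z\in z_t+\lambda(Z_t-z_t).
\]
Lemma~\ref{lem:centered} also shows that $F(z^0)-\min F\le\gap^I_t(z^0)$ is bounded. Hence the hypothesis of Theorem~\ref{thm:base} holds. The point it returns lies in $Z_t$, where $F=\Psi_t$, and we convert it to an explicit pair $(y,r)$ by Lemma~\ref{lem:round}.
\end{proof}

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\textbf{procedure} $\textsc{Follow}(I,k)$
\begin{enumerate}
\item If $k=1$, return the point of Lemma~\ref{lem:leaf} for $t=2$ and $a=1$.
\item Put $t=2^{k/2}$ and $z\gets\textsc{Follow}(I,k/2)$.
\item By Lemma~\ref{lem:recenter}, find an explicit $\wt I$ that is $(N^{-2C-3}/t)$-close to $I[z,t]$.
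\item $z'\gets\textsc{Follow}(\wt I,k/2)$.
\item Return an explicit point within $2^{-k}N^{-C-3}$ of $z\circ z'$ in the norm of $I$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
\textbf{Correctness.} We use induction on $k$. Put $\gamma=(1+2\log_2(k/2))/N$, and note that $\gamma+2/N\le1$ because $N$ is large. After Step 2 we have $\gap_t^I(z)\le\gamma$. So $I[z,t]$ is centered, and by Lemma~\ref{lem:perturb} with parameter $1$, so is $\wt I$. After Step 4 we have $\gap_t^{\wt I}(z')\le\gamma$. Lemma~\ref{lem:perturb} and \eqref{eq:compose} give
\[
\gap_{2^k}^I(z\circ z')\le\gamma+1/N .
\]
By Lemma~\ref{lem:centered}, the slacks of $z\circ z'$ are at least $2^{-k}N^{-C}$, and $\|h\|^*_\omega\le N^C$. Hence the rounding in Step 5 adds at most $1/N$ to the gap.

\textbf{Time complexity.} Step 2 passes $I$ by reference, and the recursive call reads only leading bits. Step 3 costs $\wt O(mk)$. The weights of $I$ and $\wt I$ differ by a factor of at most $N^{O(1)}t$, so Step 5 also costs $\wt O(mk)$, by Lemma~\ref{lem:round} and \eqref{eq:product}. At most $\log_2k$ recenterings occur along a branch of the recursion, so all exponents remain $N^{O(1)}$. Each level of the recursion costs $\wt O(mk)$ in total, and each of the $k$ leaves is one application of Lemma~\ref{lem:leaf}.
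\end{proof}

\section{Two-Sparse Linear Programs and Generalized Flows}\label{sec:LP}

We now prove the scale-free form of our result and deduce the main theorems from it.

\begin{theorem}[Normalized two-sparse LP]\label{thm:normalized}
Consider \eqref{eq:LP} with $\ell=0$, $u=\one$, $\|b\|_\infty\le m$, and all entries of $\ma$ and $c$ in $[-1,1]$. Let $\epsilon\in(0,\frac12]$ and $L=\log(m/\epsilon)$. A deterministic algorithm reads $O(L)$ bits of each entry, makes $\wt O(L)$ flow calls with $N=\Theta(m+L)$, performs $\wt O(mL)$ further bit operations, and returns $x\in[0,1]^m$. If the LP is feasible, then $\|\ma^\top x-b\|_\infty\le\epsilon$ and $c^\top x\le\OPT+\epsilon$.
\end{theorem}

\subsection{Recovering a Primal Solution}

The path of Section~\ref{sec:path} consists of dual points. A second, simpler recursion produces primal multipliers.

\begin{lemma}[Multipliers]\label{lem:primal}
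Given an explicit centered instance and a power of two $k\le N^{O(1)}$, we can find a bounded $x\ge0$ with $\|\ma^\top x+h\|_\omega^*\le2^{-k}$, using $\wt O(k)$ flow calls and $\wt O(mk)$ bit operations.
\end{lemma}
\begin{proof}
\textbf{Linear systems.} We first define a procedure $\textsc{Solve}(g,k)$. Its input is $g=\nabla^\top\phi$ with $\|g\|^*_\omega\le1$ and $\|\phi\|_\infty\le2$. Its output is a bounded $x$, of any sign, with $\|\ma^\top x+g\|^*_\omega\le2^{-k-2}$.

For $k=1$ let $F(y)=g^\top y+\frac12\|\ma y\|_2^2$, with each square continued linearly outside $[-4N^C,4N^C]$. Since $|g^\top y|\le N^C\|\ma y\|_\infty$, the condition $F(y)\le1$ forces $\|\ma y\|_\infty<4N^C$. Thus Theorem~\ref{thm:base} applies, and $F$ is quadratic on this sublevel set. The minimizer $y^*$ satisfies $\ma^\top\ma y^*=-g$, and $F(y)-F(y^*)=\frac12\|\ma(y-y^*)\|_2^2$ there. So we can return $\ma y$, rounded to $O(\log N)$ bits.

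For $k>1$ let $x'=\textsc{Solve}(g,k/2)$. The functional $2^{k/2+1}(g+\ma^\top x')$ has dual norm at most $\frac12$. Lemma~\ref{lem:round}(3) turns it into a valid input $g'$, with error at most $2^{-k/2-2}$. Return
\[
x=x'+2^{-k/2-1}\,\textsc{Solve}(g',k/2).
\]
Its residual is at most $2^{-k/2-1}\cdot2\cdot2^{-k/2-2}=2^{-k-2}$. By induction, $x$ has $O(k+\log N)$ bits per entry, and $\|x\|_\infty$ is at most twice the bound for $k=1$. The cost satisfies the same recurrence as that of \textsc{Follow}.

\textbf{Nonnegativity.} By \eqref{eq:kkt}, the vector $x^*=1/s^++1/s^-$ satisfies $\ma^\top x^*+h=0$. Its entries lie between $\Omega(1)$ and $O(N)$. By Lemma~\ref{lem:leaf} with $t=1$ and \eqref{eq:gap}, we can approximate $x^*$ to any inverse-polynomial error. So for any constant $a$ we can find a bounded $x^0$ with entries $\Omega(1)$ and $\|N^a(\ma^\top x^0+h)\|^*_\omega\le\frac12$. Round this functional to a valid input $g$ with error $2^{-k-1}$, and return $x^0+N^{-a}\,\textsc{Solve}(g,k)$. For large $a$ this vector is nonnegative.
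\end{proof}

\subsection{Initial and Final Points}

\begin{proof}[Proof of Theorem~\ref{thm:normalized}]
It suffices to achieve errors $O(\epsilon)$.

\textbf{Reduction to a gain matrix.} We use the doubling of \cite{hmnt93}. Replace equation $i$ by two equations $i^+$ and $i^-$ with right-hand sides $b_i$ and $-b_i$. Let row $e$ be $a\one_i+a'\one_j$, and let $\varsigma,\varsigma'$ be the signs of $a,a'$, where zero counts as positive. Replace this row by the two rows
\[
|a|\one_{i^{\varsigma}}-|a'|\one_{j^{-\varsigma'}},\qquad |a'|\one_{j^{\varsigma'}}-|a|\one_{i^{-\varsigma}},
\]
each of cost $c_e/2$. Duplicating a solution of the old LP gives a solution of the new one. Averaging the two copies of each variable maps back without increasing the residual. Both maps preserve the cost. So we may assume that $(\ma y)_e=\alpha_ey_i-\beta_ey_j$ for $e=(i,j)$, with $\alpha_e,\beta_e\in[0,1]$.

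\textbf{The dual program.} Put $M=(2m+3)/\epsilon$. In the variables $\wh y=(y,p)\in\R^V\times\R^E$, consider
\[
\min\ \sum_{e=(i,j)}(p_e-\beta_ey_j)-b^\top y\quad\text{subject to}\quad \alpha_ey_i-p_e\le c_e,\quad \beta_ey_j-p_e\le0,\quad \pm y_i\le M .
\]
Write this as $\min\{\wh h^\top\wh y:\wh\ma\wh y\le\wh c\}$, where $\wh\ma$ is a gain matrix. For multipliers $\wh x=(x,\ov x,x^+,x^-)$ of the four kinds of constraints, the equation $\wh\ma^\top\wh x+\wh h=0$ is equivalent to
\begin{equation}\label{eq:primal}
x+\ov x=\one,\qquad \ma^\top x+x^+-x^-=b ,
\end{equation}
and $\wh c^\top\wh x=c^\top x+M\one^\top(x^++x^-)$.

\textbf{Initial point.} For a large number $\mu$ put
\[
\wh y^0=(0,\ 5\mu\one),\qquad r^0=(M\one/\sqrt5,\ \sqrt5\mu\one),\qquad s^0=\wh c-\wh\ma\wh y^0,
\]
and let $I_0=(\ma_0,h_0)=(\ms_0^{-1}\wh\ma\mr_0,\ \mr_0\wh h/\mu)$. Its entries are within $O(mM/\mu)$ of those of the following instance $I_\infty$, in which the variables decouple. Each $y_i$ has the two rows $\pm y_i/\sqrt5$ and objective coefficient $0$. Each $p_e$ has two rows $-p_e/\sqrt5$ and objective coefficient $\sqrt5$. The corresponding summands of $\Psi_1$ are
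\[
-\sum_\pm\ln\Big(\big(1\pm\tfrac y{\sqrt5}\big)^2-\tfrac{r^2}5\Big)-\ln r
\qquad\text{and}\qquad
\sqrt5\,p-2\ln\Big(\big(1+\tfrac p{\sqrt5}\big)^2-\tfrac{r^2}5\Big)-\ln r .
\]
Both have zero gradient at $(0,1)$, so $\gap_1^{I_\infty}(z^0)=0$.

Fix $\mu=MN^{O(1)}$ with a large exponent. Let $t=2^k$, where $k=O(L)$ is a power of two chosen below, and let $k'\ge2k+\Theta(\log N)$ be a sufficiently large power of two of order $L$. Round the entries of $I_0$, which are $O(1)$, with error $2^{-k'}$ to obtain an explicit instance $I_1=(\ma_1,h_1)$. Lemma~\ref{lem:perturb}, applied to $I_\infty$, shows that $I_1$ is centered.

\textbf{Final point.} Compute $z=(v,r)=\textsc{Follow}(I_1,k)$, and put $s=\one-\ma_1v$. Use Lemma~\ref{lem:recenter} to find an explicit instance that is $2^{-k'}$-close to $I_1[z,t]=(\ma',h')$. It is centered by Lemma~\ref{lem:perturb}, so Lemma~\ref{lem:primal} with precision $k'$ gives a bounded $x'\ge0$ for it. The weights of $I_1[z,t]$ are at most $N^{O(1)}t$. Testing the residual against unit vectors therefore yields
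\[
\|\ma'^\top x'+h'\|_\infty\le N^{O(1)}t2^{-k'}.
\]
Put $x''=x'/(ts)$. Then $\ma_1^\top x''+h_1=(\ma'^\top x'+h')/(tr)$. By Lemma~\ref{lem:centered}, the entries of $ts$ and $tr$ are at least $N^{-C}$, and $v$ is bounded. In particular $x''$ is bounded. Since $I_0$ and $I_1$ differ entrywise by $O(2^{-k'})$, we conclude that
\[
\one-\ma_0v\ge0,\qquad (\one-\ma_0v)^\top x''\le N^{O(1)}/t,\qquad\|\ma_0^\top x''+h_0\|_\infty\le1/t .
\]

Undo the initial scaling by putting $\wh y=\wh y^0+r^0v$ and $\wh x=\mu x''/s^0\ge0$. Then $\|\wh y\|_\infty\le\mu N^{O(1)}$, and
\[
\wh s:=\wh c-\wh\ma\wh y=s^0(\one-\ma_0v)\ge0,\qquad \wh g:=\wh\ma^\top\wh x+\wh h=\mu(\ma_0^\top x''+h_0)/r^0 .
\]
Choose $k$ so that $t\ge\mu^2N^a/\epsilon$ for a large constant $a$. Then each of $\wh s^\top\wh x$, $|\wh y^\top\wh g|$ and $\|\wh g\|_1$ is at most $\epsilon$.

If the LP is feasible, an optimal solution extends to a solution $\wh x^*\ge0$ of \eqref{eq:primal} with cost $\OPT$. Weak duality gives $-\wh h^\top\wh y\le\OPT$, and so
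\[
\wh c^\top\wh x=\wh s^\top\wh x+\wh y^\top\wh g-\wh h^\top\wh y\le\OPT+2\epsilon .
\]
Write $\wh x=(x,\ov x,x^+,x^-)$. From $\|\wh g\|_1\le\epsilon$ we get $\|(x-\one)_+\|_1\le\epsilon$ and $\|\ma^\top x+x^+-x^--b\|_\infty\le\epsilon$. Since $c^\top x\ge-m-1$ and $\OPT\le m$, the cost bound gives $\one^\top(x^++x^-)\le(2m+3)/M=\epsilon$. It also gives $c^\top x\le\OPT+2\epsilon$. We compute $x$ to $O(L)$ bits, clip it to $[0,1]^m$, and return it.
\end{proof}

\subsection{Proof of Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Substitute $x=\ell+(u-\ell)\xi$ with $\xi\in[0,1]^m$. Divide equation $i$ by $\max_e|\ma_{ei}|(u_e-\ell_e)$ and the objective by $\max_e|c_e|(u_e-\ell_e)$. An equation or objective whose divisor is zero is dropped. Feasibility implies that the new right-hand sides are at most $m$ in absolute value. The divisors are at most $2W^2$, so it suffices to apply Theorem~\ref{thm:normalized} with $\epsilon=\delta/(2W^2)$. Computing the required bits of the new data, and mapping $\xi$ back to $x$, takes $O(m)$ operations on numbers of $O(\log(mW/\delta))$ bits. Theorem~\ref{thm:mcf} bounds the cost of the flow calls.
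\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The rows of $\ma$ have $\ell_1$-norm at most $2W$, so $\Delta=(2W)^n$ is always valid. Suppose first that the LP is feasible. By Cramer's rule, the coordinates of a vertex have a common denominator of at most $\Delta$. Hence a coordinate takes at most $Z=3W\Delta^2$ values over all vertices. Also, if two vertices differ in an integer objective, then they differ by at least $\Delta^{-2}$.

\textbf{Isolation.} Choose $g\in\{1,\dots,R\}^m$ uniformly, where $R$ is the least power of two that is at least $m^{a+1}Z$. Fix all entries except $g_e$. The minimum of $g^\top x$ over the optimal face is then a concave piecewise linear function of $g_e$ with at most $Z$ slopes. Away from its breakpoints, all minimizers agree in $x_e$. So with probability at least $1-m^{-a}$ the minimizer is a single vertex $x^*$. In that case $x^*$ is the unique optimum of the LP with costs $c'=3mRW\Delta^2c+g$.

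\textbf{Rounding.} Apply Theorem~\ref{thm:main} with costs $c'$ to obtain $x$. We use the following sensitivity bound \cite{cgst86}. Suppose that an integer system of inequalities in $m$ variables has subdeterminants at most $\Delta$, and that its right-hand side changes by at most $\delta$ in each entry while the system stays feasible. Then each old solution is within $m\Delta\delta$ of a new one in $\ell_\infty$.

So $x$ is within $m\Delta\delta$ of a feasible $x'$, whose $c'$-cost exceeds the optimum by at most $\delta'=\delta(1+m\Delta\|c'\|_1)$. When $x'$ is written as a convex combination of vertices, those other than $x^*$ have total weight at most $\Delta^2\delta'$. Hence $\|x'-x^*\|_\infty\le2W\Delta^2\delta'$. A choice $\delta=(mW\Delta)^{-O(1)}$ thus gives $\|x-x^*\|_\infty<1/(2\Delta^2)$. Then $x^*_e$ is the last convergent of $x_e$ with denominator at most $\Delta$, and it can be found with $\wt O(\log(mW\Delta))$ bit operations \cite{s71}.

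\textbf{Infeasibility.} We check that the reconstructed fractions have a common denominator of at most $\Delta$, stopping as soon as the running least common multiple is larger. We then verify the constraints exactly. If a check fails, or if a normalized right-hand side exceeds $m$ in absolute value, we report infeasibility. The time bound of Theorem~\ref{thm:normalized} does not assume feasibility, so the total cost is $\wt O(m\log(W\Delta))$ in all cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Write $\gamma_e=p_e/q_e$ in lowest terms, substitute $f_e=q_ex_e/D$, and multiply the equations and the objective by $D$. For both problems this gives a two-sparse LP with integer data of size at most $DW^2$. Its matrix entries are $p_e$ and $-q_e$, so $\Delta=(2W)^n$ is valid. Apply Theorem~\ref{thm:exact}, and note that $D\le W^m$.
\end{proof}

\section{Conclusion and Open Problems}

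Two-sparse LPs can be solved at a cost of $\wt O(m)$ bit operations per bit of accuracy. This determines the bit complexity of exact generalized flow on sparse graphs up to logarithmic factors, when the flow is written out in full. We have not tried to reduce those factors.

A gap remains on dense graphs. A vertex of an integer two-sparse LP has at most $n$ fractional coordinates, so its length leaves room for a bound of $\wt O((m+n^2)\log W)$, whereas we prove $\wt O(mn\log W)$. We also do not know whether the term $m\log D$ in Theorem~\ref{thm:flow} can be removed. Finally, our lower bound says nothing about algorithms that only name an optimal basis. For that task even nearly-linear time is not ruled out.

\end{document}
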